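\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Backscattering in the plane]{Backscattering determines a
penetrable medium in the plane}
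\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global uniqueness theorem for the inverse backscattering
problem in two dimensions, for both the acoustic and the Schr\"odinger
equation. The backscattering amplitude, known on an arc of directions
and an interval of wavenumbers, determines the shape and the contents
of a non-absorbing scatterer. We assume that the scatterer is enclosed
by a Lipschitz Jordan curve near which the contrast has one sign. At
this curve the contrast may jump, or it may tend to zero in a regular
way, even to infinite order. In the interior it is an arbitrary
bounded measurable function. No smallness, symmetry, analyticity,
non-trapping or genericity is assumed, and no condition is placed on
the difference of the two media. The proof extracts sums of squares of
eigenfunctions of the far-field operator from the data, computes the
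eigenfunctions of high order by means of planar orthogonal
polynomials, and removes the ambiguity caused by double eigenvalues
with a rigidity lemma for orthonormal systems.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a real, bounded, compactly supported function on $\R^2$,
called the \emph{contrast}, and let $k>0$ be a wavenumber. This paper
is about recovering $V$ from the echoes that return to the source of a
wave.

\subsection*{Wave model}
We treat two equations together. Fix $\nu\in\{0,1\}$ and consider
\begin{equation}\label{eq:model}
  (\Delta+k^2+k^{2\nu}V)u=0\qquad\text{in }\R^2 .
\end{equation}
For $\nu=1$ this describes an acoustic medium with refractive index
$1+V$. For $\nu=0$ it is the Schr\"odinger equation with potential
$-V$. For each $\omega\in\Sp$ there is exactly one solution
$u=e^{ik\omega\cdot x}+u^s$ in $H^2_{loc}$ such that $u^s$ satisfies
the Sommerfeld radiation condition; see \cite[Chapter~8]{CK}. As
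$r\to\infty$,
\[
  u^s(r\theta)=\frac{e^{i\pi/4}e^{ikr}}{\sqrt{8\pi kr}}
  \big(A(\theta,\omega,k)+O(1/r)\big),\qquad
  A(\theta,\omega,k)=k^{2\nu}\int e^{-ik\theta\cdot x}Vu\,dx .
\]
The integral operator on $L^2(\Sp)$ with kernel $A$ is the
\emph{far-field operator}, and $A(\theta,-\theta,k)$ is the
\emph{backscattering amplitude}.

\subsection*{Problem statement}
The inverse backscattering problem asks whether $A(\theta,-\theta,k)$
determines $V$. It models imaging with one device that both emits and
receives. The problem is formally determined, since the data and the
unknown depend on the same number of variables.

A related formally determined problem is to find the support of $V$
from one far-field pattern. Corner scattering \cite{BPS} solves it for
convex polygons \cite{HSV,EH}, and Bl{\aa}sten and Liu \cite{BL} proved
a stability estimate. One pattern does not in general reveal what is
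inside the polygon. Bl{\aa}sten and Liu point out that the two problems
share an obstruction. Neither set of data allows one to superpose
incident waves, so the special solutions used with full data are not
available.

\subsection*{Earlier work on backscattering}
Eskin and Ralston \cite{ER3,ER2} showed that the backscattering map
for potentials is locally invertible on a dense open set. Further
results for generic or small potentials are in \cite{St92,MU}.
Stefanov \cite{St90} proved uniqueness when one potential is pointwise
larger than the other. Rakesh and Uhlmann \cite{RU} proved it in $\R^3$
when the difference of the potentials has controlled angular
derivatives. Their paper surveys the subject and explains the gap in an
earlier claim of general uniqueness. The leading singularities of a
potential can also be recovered; see \cite{OPS,Me}.

Less is known for the acoustic equation, where the unknown bends the
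rays. Stefanov and Uhlmann \cite{SU} proved uniqueness for sound speeds
close to a constant. The recent paper \cite{GL} records the general
question as open and treats first-order polynomial perturbations.

We prove uniqueness in the plane, for both equations, under a
hypothesis on the behaviour of each contrast at its outer boundary
(Theorem~\ref{thm:main}). For contrasts with a jump this is the sign
condition customary in the theory of transmission eigenvalues
\cite{Sy}. The class includes the polygonal scatterers $\chi_P\varphi$
of \cite{BL} when $\varphi$ is real, $\inf(1+\varphi)>0$ and $\varphi$
has no zero on $\partial P$, and convexity of $P$ is not needed. It
also includes smooth contrasts. To our knowledge, this is the first
global uniqueness theorem for backscattering in a class of media whose
interior is unrestricted.

\subsection*{On a byproduct}
Along the way we describe the high-order eigenfunctions of the
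far-field operator (Proposition~\ref{prop:eig}). For small $k$ outside
a countable set, the eigenvalues near zero come in widely separated
pairs. Up to an error $O(k/l)$, the $l$-th pair belongs to the circular
waves of order $\pm l$ about a point $y_l$. This point is the centroid
of the zeros of an orthogonal polynomial attached to the scatterer.
Filonov and Pushnitski \cite{FP} used planar orthogonal polynomials to
study super-exponentially small eigenvalues of Toeplitz operators, and
Pelekanos and Leem \cite{PL} obtained eigenvalue asymptotics for the
far-field data of analytic obstacles. Here we need the eigenfunctions,
and we need them for rough media.

\subsection*{Layout}
Sections~\ref{sec:notation}--\ref{sec:idea} contain the notation, the
results and an outline of the argument. In Section~\ref{sec:spectral}
we convert backscattering data into spectral data.
Section~\ref{sec:harmonic} factors the far-field operator through a
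space of harmonic functions, and Section~\ref{sec:eig} computes its
eigenfunctions. The results are proved in Section~\ref{sec:proofs}. Two
weighted inequalities are proved in the appendix.

\section{Notation}\label{sec:notation}

\begin{enumerate}
\item We identify $\R^2$ with $\C$. Thus $x^a$ is a complex power,
  while $x\cdot\theta$ is the real scalar product. On $\Sp$ we write
  $z=\theta_1+i\theta_2$, so that $x\cdot\theta=(x/z+\bar xz)/2$.
\item The circle has total measure one, and $\hat g(a)=\ip g{z^a}$ for
  $a\in\Z$. We put
  \[
    \norm g_W=\sum_a\abs{\hat g(a)},\qquad [g]=\sup_a\abs{\hat g(a)} .
  \]
  Then $\norm{fg}_W\le\norm f_W\norm g_W$ and $[fg]\le[f]\norm g_W$. The
  symbol $O_W$ refers to the norm $\norm\cdot_W$.
\item We put $g^\sharp(\theta)=\overline{g(-\theta)}$. This is a
  multiplicative antiunitary involution, and
  $\widehat{g^\sharp}(a)=(-1)^a\overline{\hat g(-a)}$.
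\item The Herglotz wave with density $g$ is
  $H_kg(x)=\int_{\Sp}e^{ikx\cdot\theta}g(\theta)\,d\theta$. For $k>0$ it
  satisfies $H_k(g^\sharp)=\overline{H_kg}$.
\item A prime marks the objects belonging to a second contrast $V'$.
\end{enumerate}

\begin{definition}[Profile]\label{def:profile}
A function $\rho:\R^2\to[0,1]$ is a \emph{profile} if there are
$x_0\in\R^2$ and $L\ge1$ such that, for every $0<s<1$, the set
$\Omega_s=\{\rho>s\}$ is the image of the open unit disc under an
$L$-bi-Lipschitz map sending $0$ to $x_0$. We write
$\Omega=\{\rho>0\}$.
\end{definition}

The set $\Omega$ is a bounded domain, and $\rho$ has a positive lower
bound on each of its compact subsets.

\begin{definition}[Admissible contrast]\label{def:adm}
A real function $V\in L^\infty(\R^2)$ is \emph{admissible} if there are
a profile $\rho$, a compact set $E\subset\Omega$, a sign $\sigma=\pm1$
and a constant $C\ge1$ such that, almost everywhere,
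\[
  V=0\ \text{ outside }\Omega,\qquad
  C^{-1}\rho\le\sigma V\le C\rho\ \text{ in }\Omega\setminus E .
\]
If $\nu=1$ we also require a positive refractive index:
$\operatorname{ess\,inf}(1+V)>0$.
\end{definition}

For example, a bounded simply connected Lipschitz domain $\Omega$ is
the image of the unit disc under a bi-Lipschitz map $\Psi$ \cite{Tu}.
Let $h:(0,1]\to(0,1]$ be continuous, nondecreasing and equal to $1$ on
$[1/2,1]$. Then $\rho=h(1-\abs{\Psi^{-1}(x)})$, extended by zero, is a
profile. So $\sigma V$ may be comparable near $\partial\Omega$ to $1$, or
to any positive power of the distance to $\partial\Omega$. The smooth
bump $\exp(-1/(1-\abs x^2))$ on the unit disc is admissible as well. On
$E$ the contrast may jump, change sign and vanish on open sets.

\section{Statement of the uniqueness results}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $\nu\in\{0,1\}$ and let $V,V'$ be admissible contrasts. Let
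$\Theta\subset\Sp$ be infinite, and let $\Lambda\subset(0,\infty)$ have
an accumulation point in $(0,\infty)$. If
\[
  A(\theta,-\theta,k)=A'(\theta,-\theta,k)\qquad
  \text{for all }\theta\in\Theta,\ k\in\Lambda,
\]
then $V=V'$ almost everywhere.
\end{theorem}

The domains, profiles and signs of the two contrasts are unknown and
need not be related. In particular, shape and contents are recovered
together.

\begin{corollary}\label{cor:lip}
Let $V=\chi_\Omega\varphi$, where $\Omega$ is a bounded simply connected
Lipschitz domain and $\varphi\in L^\infty(\Omega)$ is real. Suppose that
$\varphi$ or $-\varphi$ has a positive lower bound near $\partial\Omega$,
and that $\operatorname{ess\,inf}(1+\varphi)>0$ if $\nu=1$. Within this
class, the backscattering amplitude on $\Theta\times\Lambda$ determines
both $\Omega$ and $\varphi$.
\end{corollary}

The hypothesis on the unknown disappears when it lies in a background
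medium. The background may be a smooth bump of arbitrarily small
height.

\begin{corollary}\label{cor:background}
Let $V_0$ be admissible, with domain $\Omega$. The map that sends $q$ to
the backscattering amplitude of $V_0+q$ on $\Theta\times\Lambda$ is
injective on the set of all real $q\in L^\infty$ with compact support in
$\Omega$, subject only to $\operatorname{ess\,inf}(1+V_0+q)>0$ if
$\nu=1$.
\end{corollary}

\section{Idea of the proofs}\label{sec:idea}

In the plane the fundamental solution has a logarithmic branch point at
$k=0$. It is classical that the scattering matrices on the different
sheets are algebraically related \cite{ST,CH}. Above a fixed $k>0$, the
far-field operators have the form $K(1-sK)^{-1}$, where $K$ is
self-adjoint and $s$ runs through an arithmetic progression. Analytic
continuation of the data gives the kernels of all these operators at
the points $(\theta,-\theta)$. From this we obtain, for each eigenvalue
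of $K$, the function $\sum_j\phi_j(\theta)^2$, where
$\phi_j=\phi_j^\sharp$ is an orthonormal basis of the eigenspace.

A simple eigenfunction is thereby known up to sign. Multiple
eigenvalues are the real difficulty, and they do occur. For instance,
symmetry under rotation by $2\pi/3$ produces them at every wavenumber.
For a double eigenvalue we learn only the product $\psi\psi^\sharp$,
where $\psi=(\phi_1+i\phi_2)/\sqrt2$. As in phase retrieval, complex
zeros can be moved from one factor to the other, so the product does
not determine the eigenspace.

We therefore use all high-order eigenspaces at once. We show that they
are spanned by functions $\psi_l,\psi_l^\sharp$ with
$\psi_l=z^le^{-iky_l\cdot\theta}+O_W(k/l)$. For two media with the same
data, write $\psi_l'=(1+g_l)\psi_l$. To leading order, for $a\ge1$,
\[
  \abs{\hat g_l(a)}=\abs{\hat g_{l+a}(-a)}=\abs{\hat g_{l+a}(a)} .
\]
The first equality comes from orthogonality and the second from the
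data. So $\abs{\hat g_l(a)}$ is nearly periodic in $l$. It also tends to
zero. When $k$ is small the errors can be absorbed, and $g_l=0$ exactly
for all large $l$.

It follows that the two far-field operators differ by an operator of
finite rank. A limit in $k$ then shows that the contrasts are equal.

\section{From backscattering to spectral data}\label{sec:spectral}

In this section the contrasts are real, bounded and supported in a disc
$B$. They need not be admissible.

Let $\Phi_k$ and $J_k$ be the operators on $L^2(B)$ with kernels
$\frac i4H_0^{(1)}(k\abs{x-y})$ and $J_0(k\abs{x-y})$. For $k>0$ we have
$J_k=H_kH_k^*$. The series expansion of the Hankel function gives
\[
  \Phi_k=G_k+\tau(k)J_k,\qquad \tau(k)=\frac i4-\frac{\log k}{2\pi}.
\]
Here $G_k$ and $J_k$ are entire families of compact operators, with real
symmetric kernels when $k$ is real. Whenever the inverse exists, set
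\begin{equation}\label{eq:T}
  T(k,t)=\big(1-k^{2\nu}V(G_k+tJ_k)\big)^{-1}k^{2\nu}V,
\end{equation}
and for $k>0$ set $K(k,t)=H_k^*T(k,t)H_k$.

For $k>0$ and $t=\tau(k)$ the inverse exists, because the scattering
problem is uniquely solvable. By the Lippmann--Schwinger equation,
$F(k)=K(k,\tau(k))$ is the far-field operator. Call a \emph{real} number
$t$ \emph{regular} for $(V,k)$ if the inverse in \eqref{eq:T} exists. By
the analytic Fredholm theorem, all real $t$ outside a discrete set are
regular.

Fix $k>0$ and a regular $t$. Then $T=T(k,t)$ is self-adjoint and commutes
with complex conjugation. Hence $K=K(k,t)$ is self-adjoint and commutes
with $\sharp$. Its kernel $K(\theta,\omega)$ is real-analytic. So the
eigenspace of an eigenvalue $\lambda\neq0$ has a finite orthonormal basis
of real-analytic functions $\phi_j=\phi_j^\sharp$. Define
\[
  p_\lambda(\theta)=\sum_j\phi_j(\theta)\overline{\phi_j(-\theta)}
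  =\sum_j\phi_j(\theta)^2 ,
\]
and put $p_\lambda=0$ if $\lambda$ is not an eigenvalue.

\begin{lemma}\label{lem:mobius}
For $s\in\C\setminus\R$ the operator $T(k,t+s)$ exists, and
\begin{equation}\label{eq:mobius}
  K(k,t+s)=K(1-sK)^{-1}.
\end{equation}
The value of the kernel of this operator at $(\theta,-\theta)$ is
\begin{equation}\label{eq:antidiag}
  f_\theta(s)=K(\theta,-\theta)
  +s\sum_{\lambda\ne0}\frac{\lambda^2p_\lambda(\theta)}{1-s\lambda},
  \qquad\text{where }\sum_{\lambda\neq0}\lambda^2\abs{p_\lambda(\theta)}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
  1-k^{2\nu}V(G_k+(t+s)J_k)
  =\big(1-k^{2\nu}V(G_k+tJ_k)\big)(1-sTH_kH_k^*).
\]
The last factor is invertible because $1-sH_k^*TH_k=1-sK$ is. The
identity $H_k^*(1-sTH_kH_k^*)^{-1}=(1-sK)^{-1}H_k^*$ gives
\eqref{eq:mobius}. The right side of \eqref{eq:mobius} equals
$K+sK(1-sK)^{-1}K$, whose kernel is
\[
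  K(\theta,\omega)+s\ip{(1-sK)^{-1}K(\cdot,\omega)}{K(\cdot,\theta)} .
\]
Expanding in eigenfunctions gives \eqref{eq:antidiag}. The summability
follows from the inequalities of Bessel and Cauchy--Schwarz.
\end{proof}

\begin{proposition}\label{prop:squares}
Suppose that $V$ and $V'$ have the same backscattering amplitude on
$\Theta\times\Lambda$. Let $k>0$ be arbitrary, and let $t$ be regular for
both contrasts. Then $p_\lambda=p_\lambda'$ for every real $\lambda\ne0$.
\end{proposition}

\begin{proof}
By the analytic Fredholm theorem, the function
\[
  \zeta\longmapsto\int_Be^{-ie^\zeta\theta\cdot x}\,
  \Big(T\Big(e^\zeta,\frac i4-\frac\zeta{2\pi}\Big)
  e^{-ie^\zeta\theta\cdot(\cdot)}\Big)(x)\,dx
\]
is meromorphic in $\C$. It is holomorphic wherever the inverse in
\eqref{eq:T} exists, and for real $\zeta$ it equals
$A(\theta,-\theta,e^\zeta)$. This amplitude is also real-analytic in
$\theta$. Hence the meromorphic functions belonging to $V$ and $V'$
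coincide for every $\theta\in\Sp$.

Evaluate them at $\zeta=\log k-2\pi im$ for $m=0,1,2,\dots$. By
Lemma~\ref{lem:mobius}, $f_\theta-f'_\theta$ vanishes at the points
$s_m=\tau(k)-t+im$, whose imaginary parts are $m+1/4$. Since
$\abs{1-s\lambda}\ge\abs{\operatorname{Im}s}/\abs s$ for real $\lambda$,
the function $(f_\theta-f'_\theta)/s^2$ is bounded and holomorphic in
the half-plane $\operatorname{Im}s>1/8$. The points $s_m$ violate the
Blaschke condition there, so $f_\theta=f_\theta'$. Finally,
\eqref{eq:antidiag} defines a meromorphic function in $\C$ whose residue
at $1/\lambda$ is $-p_\lambda(\theta)$.
\end{proof}

\section{From waves to harmonic functions}\label{sec:harmonic}

In this section and the next, $V$ is admissible and the origin is
chosen so that $x_0=0$. Fix $R$ with $\Omega\subset\{\abs x<R\}$. The
positive constants $c,C$, and those implied by $O$ and $O_W$, depend only
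on $V$ and $\rho$. In particular they do not depend on $k$, $t$ or $l$.

Let $\norm\cdot_\rho$ be the norm of $L^2_\rho=L^2(\Omega,\rho\,dx)$, and
let $\delta(x)=\dist(x,\partial\Omega)$. For a holomorphic polynomial $p$,
let $\cI p$ be its primitive that vanishes at $0$. The next lemma is
proved in the appendix. Its first part is a weighted form of an
inequality of Friedrichs \cite{Fr}.

\begin{lemma}\label{lem:weights}
Let $h=\alpha+p+\bar r$, where $\alpha\in\C$ and $p,r$ are holomorphic
polynomials vanishing at $0$. Then
\begin{equation}\label{eq:friedrichs}
  c\norm h_\rho^2\le\abs\alpha^2+\norm p_\rho^2+\norm r_\rho^2
  \le C\norm h_\rho^2 .
\end{equation}
Moreover, $\norm{\cI p}_\rho\le C\norm{\delta p}_\rho$ for every
holomorphic polynomial $p$.
\end{lemma}

Let $\hh$ be the closure of the harmonic polynomials in $L^2_\rho$. We
give it the Hilbert norm whose square is the middle term of
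\eqref{eq:friedrichs}. Its elements are harmonic in $\Omega$, and by
interior estimates their restriction to any compact subset of $\Omega$
is a compact operator. Hence multiplication by $\delta$ is compact from
$\hh$ to $L^2_\rho$. It follows that $\cI$ extends to a compact operator
on the closure of the holomorphic polynomials.

Following Vekua \cite{Ve}, define for $h=\alpha+p+\bar r\in\hh$ and
$k\in\C$
\[
  \cV_kh=\sum_{j\ge0}\frac{(-k^2/4)^j}{j!}
  \Big(\bar x^j\,\cI^j(\alpha+p)+x^j\,\overline{\cI^jr}\Big).
\]
This is an entire family of operators $\hh\to L^2_\rho$, each of which
differs from the inclusion by a compact operator. Termwise
differentiation shows that $(\Delta+k^2)\cV_kh=0$ in $\Omega$. The terms
with $j\ge1$ are divisible by $x\bar x$. So $\cV_kh$ and $h$ have the same
derivatives $\partial_x^a$ and $\partial_{\bar x}^a$ at $0$, and $\cV_k$ is
injective.

For $k>0$ define $\cB:L^2(\Sp)\to\hh$ by
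\[
  \cB z^a=\frac{(ikx/2)^a}{a!},\qquad
  \cB z^{-a}=\frac{(ik\bar x/2)^a}{a!}\qquad(a\ge0).
\]
This operator is bounded and injective, has dense range, and satisfies
$\cB(g^\sharp)=\overline{\cB g}$. Expanding
$e^{ikx\cdot\theta}=e^{ikx/(2z)}e^{ik\bar xz/2}$ shows that
$H_k=\cV_k\cB$ on $\Omega$.

Since $\abs V\le C\rho$, formula \eqref{eq:T} defines $f=T(k,t)v\in L^2(B)$
for every $v\in L^2_\rho$. It is the solution of
\begin{equation}\label{eq:LS}
  f=k^{2\nu}V\big(v+(G_k+tJ_k)f\big).
\end{equation}
For $k\neq0$ we can thus define a bounded operator $\cM(k,t)$ on $\hh$ by
\[
  \ip{\cM(k,t)h_1}{h_2}_\hh
  =\sigma k^{-2\nu}\int_\Omega\big(T(k,t)\cV_kh_1\big)\,
  \overline{\cV_{\bar k}h_2}\,dx .
\]
It is holomorphic in $(k,t)$ wherever $T(k,t)$ exists, and for $k>0$
\begin{equation}\label{eq:factor}
  \sigma k^{-2\nu}K(k,t)=\cB^*\cM(k,t)\cB .
\end{equation}

Part (b) below is a version of the discreteness of transmission
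eigenvalues. The use of large imaginary wavenumbers follows Sylvester
\cite{Sy} and Kirsch \cite{Ki}.

\begin{proposition}\label{prop:M}
\textup{(a)} There is a self-adjoint operator $\cM_0$, independent of $k$
and $t$, such that $c\le\cM_0\le C$ and $\cM(k,t)-\cM_0$ is compact.

\textup{(b)} There is a countable set $Z\subset(0,\infty)$ such that
$\cM(k,t)$ is invertible whenever $k\in(0,\infty)\setminus Z$ and $t$ is
regular.
\end{proposition}

\begin{proof}
(a) Let $\tilde V=\sigma V$ on $\Omega\setminus E$ and $\tilde V=\rho$ on
$E$. Let $\cM_0$ be the operator of the form $\int\tilde Vh_1\bar h_2$.
The bounds follow from \eqref{eq:friedrichs}. The difference is compact
by \eqref{eq:LS}, since $G_k+tJ_k$, the restriction to $E$, and $\cV_k$
minus the inclusion are all compact.

(b) First take $k=i\kappa$ with $\kappa$ large, and $t=\tau(k)$ with the
principal logarithm. Then $\Phi_k$ is the restriction of
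$(-\Delta+\kappa^2)^{-1}$ to $B$. Put $U=V$ if $\nu=1$ and
$U=-V/\kappa^2$ if $\nu=0$. In both cases $k^{2\nu}V=-\kappa^2U$ and
$c\le1+U\le C$. If $f$ solves \eqref{eq:LS}, then
$w=(-\Delta+\kappa^2)^{-1}f\in H^2(\R^2)$ satisfies
\begin{equation}\label{eq:energy}
  \kappa^{-2}\int\abs{\nabla w}^2+\int\abs w^2+\int U(v+w)\bar w=0 .
\end{equation}
For $v=0$ this forces $w=0$, so $T(k,\tau(k))$ exists.

Now let $\cM(k,\tau(k))h=0$ and $v=\cV_kh=\cV_{\bar k}h$. Then
$\int U(v+w)\bar v=0$. Adding this to \eqref{eq:energy} gives
$\int(U\abs{v+w}^2+\abs w^2)\le0$, and the integrand is at least
$U\abs v^2/(1+U)$. Subtracting its complex conjugate from
\eqref{eq:energy} gives
$\int U\abs v^2=\kappa^{-2}\int\abs{\nabla w}^2+\int(1+U)\abs w^2$.
Therefore
\[
  \int\frac U{1+U}\abs v^2\le0\le\int U\abs v^2 .
\]
Since $U$ has one sign on $\Omega\setminus E$, one of these inequalities
yields
\[
  \int_{\Omega\setminus E}\rho\abs v^2\le C\int_E\abs v^2 ,
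\]
with $C$ independent of $\kappa$. Choose a real $\xi\in C_c^\infty(\Omega)$
equal to $1$ near $E$. Testing $\Delta v=\kappa^2v$ with $\xi^2\bar v$
gives
\[
  \kappa^2\int_E\abs v^2\le\int\abs{\nabla\xi}^2\abs v^2
  \le C\int_{\Omega\setminus E}\rho\abs v^2 .
\]
For large $\kappa$ we conclude that $v=0$, and so $h=0$. By (a),
$\cM(k,\tau(k))$ is invertible.

The set of $k\in\C\setminus(-\infty,0]$ at which $T(k,\tau(k))$ exists is
the complement of a discrete subset. It is therefore connected, and it
contains $(0,\infty)$. By the analytic Fredholm theorem on this set,
$\cM(k,\tau(k))$ is invertible for all $k>0$ outside a countable set $Z$.

Finally, let $k\in(0,\infty)\setminus Z$, let $t$ be regular, and suppose
$\cM(k,t)h=0$. Then $f=T(k,t)\cV_kh$ is orthogonal to all Herglotz waves,
so $J_kf=0$. Hence $f$ also solves \eqref{eq:LS} with $\tau(k)$ in place
of $t$. This gives $\cM(k,\tau(k))h=0$, so $h=0$. By (a), $\cM(k,t)$ is
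invertible.
\end{proof}

\section{Eigenfunctions of high order}\label{sec:eig}

From now on $0<k<k_0$, where $k_0\le1/R$ is small and depends only on $V$
and $\rho$.

\subsection*{A basis adapted to the scatterer}
For $l\ge1$ let $\pi_l$ be the polynomial of least $L^2_\rho$-norm among
the monic holomorphic polynomials of degree $l$ that vanish at $0$. These
polynomials are mutually orthogonal. Put $\mu_l=\norm{\pi_l}_\rho$. Let
$S_{l,j}$ be the $j$-th elementary symmetric function of the $l$ zeros of
$\pi_l$, divided by $\binom lj$, and let $S_{l,j}=0$ for $j>l$. Then
$S_{l,0}=1$, $S_{l,l}=0$, and $y_l=S_{l,1}$ is the centroid of the zeros.

\begin{lemma}\label{lem:poly}
For $m\ge l\ge1$ and $j\ge1$,
\[
  \mu_{l+1}\le R\mu_l,\quad \abs{S_{l,j}}\le R^j,\quad
  \abs{y_m-y_l}\le2R\,\frac{m-l}m,\quad
  \abs{S_{l,j}-y_l^j}\le\frac{j^2R^j}l .
\]
\end{lemma}

\begin{proof}
For the first bound, compare $\pi_{l+1}$ with $x\pi_l$. Next compress
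multiplication by $x$ to the span of $x,\dots,x^{l-1}$. The compression
has norm at most $R$, and in this basis it is the companion matrix of
$\pi_l/x$. So the zeros of $\pi_l$ have modulus at most $R$, which gives
the second bound. Taking the trace gives
$ly_l=\sum_{j<l}\ip{x\pi_j}{\pi_j}_\rho/\mu_j^2$. Hence
$\abs{my_m-ly_l}\le R(m-l)$, and the third bound follows.

For $j\le l$, the number $y_l^j$ is the mean of the products of $j$ zeros
over all $j$-tuples of indices. The number $S_{l,j}$ is the mean over the
tuples with distinct entries. The remaining tuples form a proportion of
at most $j(j-1)/(2l)$, which gives the last bound. For $j>l$ that bound
is trivial.
\end{proof}

Put $\eta_0=e_0=1$ and $b_0=1$. For $l\ge1$ put
\[
  \eta_l=\sum_{j=0}^{l-1}\frac{(-ik/2)^j}{j!}S_{l,j}\,z^{l-j},\qquad
  e_l=\frac{i^l\pi_l}{\mu_l},\qquad b_l=\frac{\mu_l}{2^l\,l!},
\]
and $\eta_{-l}=(-1)^l\eta_l^\sharp$, $e_{-l}=(-1)^l\bar e_l$. For $m\in\Z$
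let $\beta_m=k^{\abs m}b_{\abs m}$. Then $(e_m)_{m\in\Z}$ is an orthonormal
basis of $\hh$. The definitions and Lemma~\ref{lem:poly} give
\begin{equation}\label{eq:beta}
  \cB\eta_m=\beta_me_m\quad(m\in\Z),\qquad
  \frac{\beta_{l+1}}{\beta_l}\le\frac{Ck}{l+1}\le\frac12\quad(l\ge0).
\end{equation}

Let $\cN$ be the matrix whose $m$-th column is $\hat\eta_m$. Its diagonal
entries are $1$, and its entries at distance $j$ from the diagonal have
modulus at most $(kR/2)^j/j!$. So $\cN-1$ and $\cN^*-1$ have norm $O(k)$ on
both $\ell^1(\Z)$ and $\ell^2(\Z)$. For $g\in L^2(\Sp)$ define two
sequences of coordinates by
\[
  g=\sum_mc_m(g)\eta_m,\qquad d_m(g)=\ip g{\eta_m}.
\]
They are $\cN^{-1}\hat g$ and $\cN^*\hat g$. For $l\ge1$ set
\[
  \abs g_l=\sum_{\abs m<l}\abs{c_m(g)}+\sum_{\abs m>l}\abs{d_m(g)},
  \qquad w_l(\theta)=z^le^{-iky_l\cdot\theta}.
\]
Note that $\abs{g^\sharp}_l=\abs g_l$. Also
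$w_l^\sharp=(-1)^lz^{-l}e^{-iky_l\cdot\theta}$, so $w_l$ and $w_l^\sharp$
are orthonormal.

\begin{lemma}\label{lem:approx}
Let $l\ge1$ and $\norm g_{L^2}=1$. There are $\alpha_1,\alpha_2\in\C$ such
that
\[
  \norm{g-\alpha_1w_l-\alpha_2w_l^\sharp}_W\le2\abs g_l+Ck/l .
\]
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{eq:wl}
  \abs{w_l}_l\le Ck/l .
\end{equation}
Write $w_l=z^lPQ$ with $P=e^{-iky_l/(2z)}$ and
$Q=e^{-ik\bar y_lz/2}=1/\bar P$. Since $\abs{y_l}\le R$,
\begin{equation}\label{eq:moment}
  \norm{w_l-z^l}_W\le Ck,\qquad
  \sum_{n\in\Z}\abs n\,\abs{\hat w_l(l+n)}\le Ck .
\end{equation}
For $m\ge l$ put $r_m=\eta_m-z^mP=\sum_{j\ge1}r_{m,j}z^{m-j}$. By
Lemma~\ref{lem:poly},
\begin{equation}\label{eq:rmj}
  \abs{r_{m,j}}=\frac{(k/2)^j}{j!}\abs{S_{m,j}-y_l^j}
  \le\frac{(kR/2)^j}{j!}\,\frac{j\,(j+2(m-l))}l .
\end{equation}
Thus $\norm{r_{l+n}}_W\le Ck(1+n)/l$ for $n\ge0$, and
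\[
  w_l=\sum_{n\ge0}\hat Q(n)z^{l+n}P
  =\sum_{n\ge0}\hat Q(n)\eta_{l+n}+O_W(k/l).
\]
This shows that $\sum_{\abs m<l}\abs{c_m(w_l)}\le Ck/l$.

For $m>l$ we have $\ip{w_l}{z^mP}=\int z^{l-m}P\,d\theta=0$, because $P$
contains no positive power of $z$. So $d_m(w_l)=\ip{w_l}{r_m}$. Writing
$m-j=l+n$ and using \eqref{eq:moment} and \eqref{eq:rmj}, we get
\[
  \sum_{m>l}\abs{d_m(w_l)}
  \le\frac1l\sum_{j\ge1}\frac{j(kR/2)^j}{j!}
  \sum_{n\in\Z}(3j+2\abs n)\abs{\hat w_l(l+n)}\le\frac{Ck}l .
\]
For $m<-l$ the function $\eta_m$ contains only negative powers of $z$.
Hence $\sum_{m<-l}\abs{d_m(w_l)}\le C\sum_{a<0}\abs{\hat w_l(a)}\le Ck/l$
by \eqref{eq:moment}. This proves \eqref{eq:wl}.

Consider the map that sends $\hat f$ to the sequence equal to $c_m(f)$ for
$\abs m\le l$ and to $d_m(f)$ for $\abs m>l$. It differs from the identity
by $O(k)$ on both $\ell^1$ and $\ell^2$. By a Neumann series, every
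$f\in L^2(\Sp)$ satisfies
\begin{equation}\label{eq:mixed}
  \norm f_W\le2\big(\abs f_l+\abs{c_l(f)}+\abs{c_{-l}(f)}\big).
\end{equation}
By \eqref{eq:moment}, the coordinates $c_{\pm l}$ of $w_l$ and $w_l^\sharp$
form the matrix $\operatorname{diag}(1,(-1)^l)+O(k)$. So there are
$\alpha_1,\alpha_2=O(1)$ such that $f=g-\alpha_1w_l-\alpha_2w_l^\sharp$ has
$c_{\pm l}(f)=0$. Now apply \eqref{eq:mixed} and \eqref{eq:wl}.
\end{proof}

\subsection*{The spectrum near zero}
In the next proposition it is essential that $C_1$ does not depend on
$k$. The threshold $l_0$ may depend on $k$ and $t$ in any way.

\begin{proposition}\label{prop:eig}
There is $C_1>1$, depending only on $V$ and $\rho$, with the following
property. Let $k\in(0,k_0)\setminus Z$, let $t$ be regular, and let $X_l$
be the spectral subspace of $K=K(k,t)$ for the interval
\[
  I_l=\sigma k^{2\nu}\beta_l^2\,[C_1^{-1},C_1].
\]
Then there is $l_0$ such that:
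\begin{enumerate}
\item[(a)] the intervals $I_l$, $l\ge l_0$, are disjoint, and
  $\bigoplus_{l\ge l_0}X_l$ has finite codimension in $L^2(\Sp)$;
\item[(b)] for $l\ge l_0$ the space $X_l$ has dimension two, and it has
  an orthonormal basis $\psi_l,\psi_l^\sharp$ with
  \[
    \norm{\psi_l-z^le^{-iky_l\cdot\theta}}_W\le\frac{C_1k}l,\qquad
    \sum_{\lambda\in I_l}p_\lambda=2\psi_l\psi_l^\sharp .
  \]
\end{enumerate}
The same holds, with a larger $l_0$, for any larger value of $C_1$.
\end{proposition}

\begin{proof}
We work with $\tilde K=\sigma k^{-2\nu}K=\cB^*\cM\cB$, where
$\cM=\cM(k,t)$; see \eqref{eq:factor}. It is compact and self-adjoint, and
it is injective by Proposition~\ref{prop:M}(b).

\emph{Step 1: the compact part of $\cM$ is negligible.} Let
$\tilde K\phi=\lambda\phi$ with $\norm\phi_{L^2}=1$. Write $c_m,d_m$ for
the coordinates of $\phi$, and put $h=\cB\phi$. By \eqref{eq:beta},
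\begin{equation}\label{eq:eigen}
  h=\sum_m\beta_mc_me_m,\qquad \lambda=\ip{\cM h}h,\qquad
  \lambda d_m=\beta_m\ip{\cM h}{e_m}.
\end{equation}
Also $\abs{c_m},\abs{d_m}\le2$ and $\abs\lambda\le\norm\cM\norm h^2$.
Therefore
\[
  \frac{\abs{\ip{\cM h}{e_m}}}{\norm h}
  \le\frac{2\,(\norm\cM\abs\lambda)^{1/2}}{\beta_m}.
\]
Along any sequence of eigenfunctions with $\lambda\to0$, the vectors
$\cM h/\norm h$ thus tend weakly to zero. Since $\cM$ is invertible, so do
the vectors $h/\norm h$. Hence $\norm{(\cM-\cM_0)h}/\norm h\to0$. It follows
that, when $\abs\lambda$ is below a threshold depending on $k$ and $t$,
\begin{equation}\label{eq:uniform}
  c\norm h^2\le\lambda\le C\norm h^2,\qquad\norm{\cM h}\le C\norm h .
\end{equation}
These constants come from $\cM_0$ alone.

\emph{Step 2: location of the small eigenvalues.} For such $\lambda$,
\eqref{eq:eigen} and \eqref{eq:uniform} give
\begin{equation}\label{eq:cd}
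  \abs{c_m}\le C\sqrt\lambda/\beta_m,\qquad
  \abs{d_m}\le C\beta_m/\sqrt\lambda .
\end{equation}
Together with $\abs{c_m},\abs{d_m}\le2$, this yields
\[
  1=\sum_mc_m\bar d_m
  \le C\sum_m\min\Big(\frac{\sqrt\lambda}{\beta_m},
  \frac{\beta_m}{\sqrt\lambda}\Big).
\]
By \eqref{eq:beta}, the last sum is at most eight times its largest term.
So there is $l\ge0$ with
$\lambda\in\tilde I_l:=\beta_l^2[C_1^{-1},C_1]$, provided $C_1$ is large
enough. Since $\beta_{l+1}/\beta_l\to0$, these intervals are eventually
disjoint, and $l\to\infty$ as $\lambda\to0$. As $\tilde K$ is compact and
injective, (a) follows. Enlarging $C_1$ does not change $X_l$ for large
$l$.

For an eigenvalue $\lambda\in\tilde I_l$ with $l$ large, \eqref{eq:cd} and
\eqref{eq:beta} give
\[
  \abs\phi_l\le C\sum_{\abs m<l}\frac{\beta_l}{\beta_m}
  +C\sum_{\abs m>l}\frac{\beta_m}{\beta_l}\le\frac{Ck}l .
\]
By Lemma~\ref{lem:approx},
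\begin{equation}\label{eq:nearplane}
  \phi=\alpha_1w_l+\alpha_2w_l^\sharp+O_W(k/l).
\end{equation}

\emph{Step 3: counting.} Three orthonormal vectors cannot all be close to
one plane. So \eqref{eq:nearplane} implies $\dim X_l\le2$ for large $l$.

By Proposition~\ref{prop:M}(a), we have
$\operatorname{Re}\ip{\cM h}h\ge c\norm h^2$ on a subspace of $\hh$ of
finite codimension $N$. On the span of the $\eta_m$ with $\abs m\le l$ we
have $\norm{\cB g}\ge\beta_l\norm g/2$. By the min--max principle,
$\tilde K$ has at least $2l+1-N$ eigenvalues, counted with multiplicity,
that are at least $c\beta_l^2/4$. For large $l$, none of them lies in any
$\tilde I_m$ with $m>l$. Together with (a), this shows that the sums
$\sum_{l_0\le m\le l}(2-\dim X_m)$ are bounded. Hence $\dim X_l=2$ for all
large $l$.

\emph{Step 4: the basis.} Take an orthonormal basis of $X_l$ made of
eigenfunctions $\phi_j=\phi_j^\sharp$, $j=1,2$. Then
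$\sum_{\lambda\in I_l}p_\lambda=\phi_1^2+\phi_2^2$. Average
\eqref{eq:nearplane} with its image under $\sharp$. This shows that, up to
$O_W(k/l)$, each $\phi_j$ is a real linear combination of the orthonormal
functions
\[
  f_1=\frac{w_l+w_l^\sharp}{\sqrt2},\qquad
  f_2=\frac{w_l-w_l^\sharp}{i\sqrt2}.
\]
The matrix of coefficients is within $O(k/l)$ of an orthogonal matrix.
After a real orthogonal change of basis in $X_l$, which preserves
$\phi_1^2+\phi_2^2$, we therefore have $\phi_j=f_j+O_W(k/l)$. Then
$\psi_l=(\phi_1+i\phi_2)/\sqrt2$ satisfies (b), after enlarging $C_1$ if
necessary.
\end{proof}

We may now drop the normalisation $x_0=0$. Translating $V$ by $x_0$
replaces $K$ by $e^{-ikx_0\cdot\theta}Ke^{ikx_0\cdot\theta}$, and
multiplication by $e^{-ikx_0\cdot\theta}$ commutes with $\sharp$. So
Proposition~\ref{prop:eig} holds for every admissible contrast, with $y_l$
replaced by $y_l+x_0$. We keep the notation $y_l$ for these points. The
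sequences $b_l$ and $y_l$ do not depend on $k$, and
\begin{equation}\label{eq:by}
  \frac{b_{l+1}}{b_l}\to0,\qquad\abs{y_l}\le C,\qquad
  \abs{y_m-y_l}\le C\,\frac{m-l}m\quad(m\ge l).
\end{equation}

\section{Uniqueness proofs}\label{sec:proofs}

We need two more lemmas. The first one removes the ambiguity in
factoring $\psi_l\psi_l^\sharp$.

\begin{lemma}[Rigidity]\label{lem:rigid}
There is an absolute constant $\varepsilon>0$ with the following
property. Let $l_0\ge1$, and let $(\psi_l)_{l\ge l_0}$ and
$(\psi_l')_{l\ge l_0}$ be orthonormal sequences in $L^2(\Sp)$. Suppose that
for all $m>l\ge l_0$:
\begin{enumerate}
\item[(i)] $\norm{z^{-l}\psi_l-1}_W\le1/2$;
\item[(ii)] $\norm{z^{m-l}\psi_l\overline{\psi_m}-1}_W\le\varepsilon(m-l)/m$;
\item[(iii)] $\norm{\psi_l'-\psi_l}_W\le\varepsilon/l$;
\item[(iv)] $\psi_l'(\psi_l')^\sharp=\psi_l\psi_l^\sharp$.
\end{enumerate}
Then $\psi_l'$ is a constant multiple of $\psi_l$ for every $l\ge l_0$.
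\end{lemma}

\begin{proof}
In this proof $C$ denotes absolute constants. By (i) and (iii), we have
$\psi_l'=(1+g_l)\psi_l$ with $\norm{g_l}_W\le2\varepsilon/l$. Multiply
$\psi_l'$ by a unimodular constant so that $1+\hat g_l(0)>0$. This
preserves orthonormality and (iv), and we still have
$\norm{g_l}_W\le C\varepsilon/l$. In particular
\[
  \Gamma=\sup_{l\ge l_0}\,l\,[g_l]
\]
is finite. We show that $\Gamma=0$.

By (i) and (iv), $g_l+g_l^\sharp=-g_lg_l^\sharp$, and
$[g_lg_l^\sharp]\le C\varepsilon\Gamma/l^2$. Since $\hat g_l(0)$ is real,
\begin{equation}\label{eq:reflect}
  \abs{\hat g_l(0)}\le\frac{C\varepsilon\Gamma}{l^2},\qquad
  \abs{\hat g_l(-a)}\le\abs{\hat g_l(a)}+\frac{C\varepsilon\Gamma}{l^2}
  \quad(a\ge1).
\end{equation}

Let $a\ge1$ and $m=l+a$. By (ii), $\psi_l\overline{\psi_m}=z^{-a}(1+r)$ with
$\norm r_W\le\varepsilon a/m$. Both sequences are orthogonal, so
\[
  0=\ip{\psi_l'}{\psi_m'}-\ip{\psi_l}{\psi_m}
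  =\int_{\Sp}\big(g_l+\overline{g_m}+g_l\overline{g_m}\big)
  z^{-a}(1+r)\,d\theta .
\]
It follows that
\[
  \big|\hat g_l(a)+\overline{\hat g_m(-a)}\big|
  \le([g_l]+[g_m])\norm r_W+[g_l]\norm{g_m}_W\norm{1+r}_W
  \le C\varepsilon\Gamma\frac a{lm}.
\]
Combine this with \eqref{eq:reflect} at the index $m$. Since
$1/m^2\le a/(lm)=1/l-1/m$, we obtain
\[
  \abs{\hat g_l(a)}\le\abs{\hat g_{l+a}(a)}
  +C\varepsilon\Gamma\Big(\frac1l-\frac1{l+a}\Big).
\]
Apply this at $l,l+a,l+2a,\dots$. The errors telescope, and
$\hat g_{l+na}(a)\to0$ as $n\to\infty$. Hence
$\abs{\hat g_l(a)}\le C\varepsilon\Gamma/l$ for all $a\ge1$. By
\eqref{eq:reflect}, a bound of the same form holds for $a\le0$. Thus
$\Gamma\le C\varepsilon\Gamma$, and $\Gamma=0$ if $\varepsilon$ is small
enough.
\end{proof}

The second lemma uses a theorem of Luecking \cite{Lu}: if $\mu$ is a
compactly supported complex measure on $\C$ and the matrix
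$\big(\int x^a\bar x^b\,d\mu\big)_{a,b\ge0}$ has finite rank, then $\mu$ has
finite support.

\begin{lemma}\label{lem:rank}
Let $V,V'$ be real, bounded and compactly supported. If $F(k)-F'(k)$ has
finite rank for uncountably many $k>0$, then $V=V'$ almost everywhere.
\end{lemma}

\begin{proof}
For some integer $r$, the rank is at most $r$ for uncountably many $k$. The
minors of $F(k)-F'(k)$ in the basis $(z^a)$ are real-analytic in $k$. So
the rank is at most $r$ for every $k>0$. Put $q=V-V'$.

Let $\nu=1$ and $k\to0$. On $L^2(B)$ we have
$\norm{\Phi_k}=O(\abs{\log k})$, so $k^{-2}T(k,\tau(k))\to V$ in operator
norm. For $a\ge0$ we also have $a!\,(ik/2)^{-a}H_kz^a\to x^a$ uniformly on
$B$. After rescaling its rows and columns, the matrix
$\big(\ip{(F-F')z^a}{z^b}\big)_{a,b\ge0}$ therefore converges entrywise to
$\big(\int qx^a\bar x^b\,dx\big)_{a,b\ge0}$. The limit has rank at most $r$,
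and Luecking's theorem gives $q=0$.

Let $\nu=0$ and $k\to\infty$. On $L^2(B)$ we have $\norm{\Phi_k}=O(1/k)$ by
Agmon's estimate \cite{Ag}. Hence, uniformly in the directions,
\[
  (A-A')(\theta,\omega,k)=\int e^{-ik(\theta-\omega)\cdot x}q\,dx+O(1/k).
\]
Fix a unit vector $e$ and put $f(a)=\int e^{-iae\cdot x}q\,dx$ for $a\in\R$.
Use the directions $\theta(a)=(a/k)e+(1-a^2/k^2)^{1/2}e^\perp$, which
satisfy $k(\theta(a)-\theta(b))\to(a-b)e$. In the limit, the rank bound
gives $\det\big(f(a_i-b_j)\big)_{i,j=0}^r=0$ for all real $a_i,b_j$. So any
$r+1$ distinct translates of $f$ are linearly dependent. But $f$ is the
Fourier transform of the integrable function
$s\mapsto\int q(se+s_1e^\perp)\,ds_1$. This function is therefore
annihilated by multiplication by a nonzero exponential sum, and so it
vanishes almost everywhere. Thus $f=0$ for every $e$, and $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
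Apply Proposition~\ref{prop:eig} to $V$ and $V'$, with common constants
$k_0$ and $C_1$. Constants may now depend on both contrasts. For each
$k\in(0,k_0)\setminus(Z\cup Z')$ choose $t$ regular for both. By
Proposition~\ref{prop:squares}, $p_\lambda=p_\lambda'$ for all
$\lambda\neq0$.

\emph{Step 1: matching the eigenvalues.} A sufficiently small eigenvalue
of $K$ has multiplicity one or two. So $p_\lambda$ equals $\phi_1^2$ or
$(\phi_1+i\phi_2)(\phi_1-i\phi_2)$. In both cases it is a product of nonzero
real-analytic functions, and hence it is not identically zero. The same
holds for $K'$. Consequently $K$ and $K'$ have the same eigenvalues near
zero, and $\sigma=\sigma'$.

By \eqref{eq:by}, two small eigenvalues lie in the same $I_l$ exactly when
their ratio belongs to $[C_1^{-2},C_1^2]$. The same criterion applies to
the intervals $I'_l$. So both families divide the small eigenvalues into
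the same groups, and both list these groups in order of size. Hence there
is an integer $j=j(k)$ such that $I_l$ and $I'_{l+j}$ contain the same
eigenvalues for all large $l$. In particular,
\begin{equation}\label{eq:shift}
  C_1^{-1}\le k^j\,\frac{b'_{l+j}}{b_l}\le C_1\qquad\text{for all large }l.
\end{equation}
Since $b'_{l+1}/b'_l\to0$, there is at most one $j$ for which the sequence
$b'_{l+j}/b_l$ stays away from both $0$ and $\infty$. So $j$ does not depend
on $k$. Take the upper limit as $l\to\infty$ in \eqref{eq:shift}, and then
let $k\to0$. This forces $j=0$.

\emph{Step 2: matching the eigenspaces.} By Step~1 and
Proposition~\ref{prop:eig}(b),
\[
  \psi_l\psi_l^\sharp=\psi_l'(\psi_l')^\sharp\qquad\text{for all large }l.
\]
Inserting the asymptotics of $\psi_l$ and $\psi_l'$, we get
$e^{2ik(y_l'-y_l)\cdot\theta}=1+O(k/l)$, uniformly in $\theta$. Decrease
$k_0$ so that $2k\abs{y_l'-y_l}\le1$ for all $l$. Then
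$\abs{y_l'-y_l}\le C/l$, and so
\[
  \norm{\psi_l'-\psi_l}_W\le Ck/l .
\]
For $m>l$ we have $1/l\le2(m-l)/m$. Hence \eqref{eq:by} and
Proposition~\ref{prop:eig}(b) also give
\[
  \norm{z^{-l}\psi_l-1}_W\le Ck,\qquad
  \norm{z^{m-l}\psi_l\overline{\psi_m}-1}_W\le Ck\,\frac{m-l}m .
\]
These constants do not depend on $k$. So, after decreasing $k_0$ once
more, Lemma~\ref{lem:rigid} applies from some index on. It shows that
$X_l=X_l'$ for all large $l$.

\emph{Step 3: conclusion.} For such $l$, take an orthonormal basis
$\phi_1=\phi_1^\sharp$, $\phi_2=\phi_2^\sharp$ of $X_l$. In this basis the
restriction of $K-K'$ to $X_l$ has a real symmetric matrix $(D_{ij})$.
Evaluating the kernel of the restriction at $(\theta,-\theta)$ gives
\[
  \sum_{i,j}D_{ij}\phi_i\phi_j
  =\sum_{\lambda\in I_l}\lambda\,(p_\lambda-p_\lambda')=0 .
\]
A nonzero quadratic form in two variables is a product of two nonzero
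complex linear forms. Since $\phi_1$ and $\phi_2$ are linearly independent
and real-analytic, we must have $D=0$.

By Proposition~\ref{prop:eig}(a), $K-K'$ therefore has finite rank. With
$s=\tau(k)-t$, formula \eqref{eq:mobius} gives
\[
  F(k)-F'(k)=(1-sK)^{-1}(K-K')(1-sK')^{-1}.
\]
So $F(k)-F'(k)$ has finite rank for every
$k\in(0,k_0)\setminus(Z\cup Z')$. Lemma~\ref{lem:rank} now gives $V=V'$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:lip} and~\ref{cor:background}]
In Corollary~\ref{cor:lip} the contrast is admissible with
$\rho=\chi_\Omega$, so $V$ is determined. The set
$\R^2\setminus\overline\Omega$ is the unbounded component of the complement
of the support of $V$, so $\Omega$ is determined too. In
Corollary~\ref{cor:background}, the contrast $V_0+q$ is admissible with the
profile of $V_0$, once the support of $q$ has been added to $E$.
\end{proof}

\section{Appendix}

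\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Fix $0<s<1$, and put $D=\Omega_s$ and $\delta_D=\dist(\cdot,\partial D)$. The
constants below depend only on $L$. Note that
$\{\abs x<1/L\}\subset D\subset\{\abs x<L\}$.

Hardy's inequality states that
$\int_0^1\abs f^2dr\le4\int_0^1(1-r)^2\abs{\partial_rf}^2dr$ when $f(0)=0$.
Let $u$ be Lipschitz on the unit disc and let $0<a<1$. Multiply $u$ by a
radial cutoff that vanishes for $\abs x<a/2$ and equals $1$ for $\abs x>a$,
and apply the inequality on each ray. This gives
\[
  \int_{\abs x<1}\abs u^2\le C_a\int_{\abs x<1}(1-\abs x)^2\abs{\nabla u}^2
  +C_a\int_{\abs x<a}\abs u^2 .
\]
Take $a=1/(2L^2)$ and transfer this to $D$ by the map in
Definition~\ref{def:profile}. That map changes areas, gradients and
distances to the boundary by bounded factors. We obtain
\[
  \norm u_{L^2(D)}\le C\norm{\delta_D\nabla u}_{L^2(D)}
  +C\norm u_{L^2(\abs x<1/(2L))}.
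\]
Suppose that $u$ is a holomorphic polynomial with $u(0)=0$. By the mean
value property of $\partial_xu$, the last term is at most
$C\norm{\delta_D\partial_xu}_{L^2(D)}$. Hence
\begin{equation}\label{eq:hardy}
  \norm u_{L^2(D)}\le C\norm{\delta_D\partial_xu}_{L^2(D)} .
\end{equation}

Taking $u=\cI p$ and using $\delta_D\le\delta$, we get
$\norm{\cI p}_{L^2(D)}\le C\norm{\delta p}_{L^2(D)}$.

Next let $h=\alpha+p+\bar r$ be as in the lemma. Testing $\Delta h=0$ with
$\delta_D^2\bar h$ gives
$\norm{\delta_D\nabla h}_{L^2(D)}\le2\norm h_{L^2(D)}$. Since
$\partial_xp=\partial_xh$ and $\partial_xr=\partial_x\bar h$, inequality
\eqref{eq:hardy} bounds the $L^2(D)$-norms of $p$ and $r$ by
$C\norm h_{L^2(D)}$. The same bound then holds for $\abs\alpha$.

Square these estimates and integrate over $0<s<1$. Since
$\rho=\int_0^1\chi_{\Omega_s}\,ds$, this gives the estimate for $\cI$ and
the upper bound in \eqref{eq:friedrichs}. The lower bound is the triangle
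inequality.
\end{proof}

\section{Concluding remark}

Theorem~\ref{thm:main} does not settle the backscattering problem for all
compactly supported contrasts. Both media must be admissible. This
excludes contrasts that change sign along the outer boundary. It also
excludes several separate bodies, unless they lie in a common background
as in Corollary~\ref{cor:background}. Admissibility enters only through
Proposition~\ref{prop:eig} and \eqref{eq:by}, so the theorem extends to
any class for which these can be proved.

The argument relies on analytic continuation in $k$ and gives no stability
estimate. It is two-dimensional in two respects: it uses the logarithmic
branch point at $k=0$, and it uses the grouping of the eigenvalues in
pairs. The three-dimensional problem is not addressed here.

\end{document}
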